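\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\Wit}{\mathfrak X}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Beu}{\mathcal B}
\newcommand{\Cau}{\mathcal P}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Short curves along Weil--Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the minimal length of a curve along a Weil--Petersson geodesic in terms of the subsurface coefficients of the endpoints.
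The bound is a constant divided by the sum of the large coefficients of the subsurfaces which the curve bounds, and this rate is optimal.
It follows that a curve which is short in a doubly degenerate hyperbolic 3-manifold is short along any Weil--Petersson geodesic with the same ending laminations.
It also follows that a ray which pinches no curve has a filling ending lamination.
Both statements were conjectured by Brock, Masur and Minsky.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a compact, connected, oriented surface of complexity $\xi(S)\ge1$, and $\T$ is the Teichm\"uller space of finite-area hyperbolic structures on its interior.
Following Masur and Minsky~\cite{mm2}, a pair of points of $\T$, or a pair of laminations, has a coefficient $d_U$ for each subsurface $U$ of~$S$.
These numbers predict which curves are short in various geometric objects attached to the pair.
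In a doubly degenerate hyperbolic 3-manifold, a curve is short exactly when it bounds a subsurface with large coefficient~\cite{minsky,bcm}.
Rafi showed that such curves are also short along the corresponding Teichm\"uller geodesic~\cite{rafi}.

Weil--Petersson geodesics have no explicit description, and less is known about them.
Brock, Masur and Minsky conjectured that their short curves are the same as those of the 3-manifold \cite[Conjecture~1.8]{bmm1}; see \cite[Conjecture~1.3]{modami} for the formulation using coefficients.
One implication is false, since Minsky and Modami found short curves which bound no subsurface with large coefficient~\cite{minskymodami}.
The other implication says that a large coefficient forces the boundary of the subsurface to become short.
Towards this, Brock, Masur and Minsky proved that a large coefficient forces \emph{some} curve to become short~\cite{bmm2}.
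Modami proved that the boundary becomes short when the end invariants are ``narrow'' and the combinatorics inside the subsurface are bounded \cite[Theorem~6.8]{modami}.

In this paper, we prove this implication in general, with an optimal rate.
The organising idea comes from work of Vokes~\cite{vokes}: a graph of multicurves is controlled by its \emph{witnesses}, the subsurfaces which all of its vertices cut.
The non-annular subsurfaces bounded by a given side of a curve $\alpha$ are the witnesses for the graph of pairs of pants adjacent to that side.
The sum of their coefficients is therefore a distance in this graph.
To bound it, we need only count how often the short pair of pants next to $\alpha$ changes along the geodesic.
We show that it changes boundedly often while $1/\ell_\alpha$ changes by~1.

\subsection{Statement of results}

For a curve $\alpha$, let $\Wit_\alpha$ be the set of subsurfaces of positive complexity which have $\alpha$ as a boundary curve, and let $d_\alpha$ be the coefficient of the annulus with core~$\alpha$.
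Put $[t]_K=t$ if $t\ge K$ and $[t]_K=0$ otherwise, and define
\[ \omega_\alpha(x,y)=[d_\alpha(x,y)]_K+\sum_{U\in\Wit_\alpha}[d_U(x,y)]_K . \]
This is coarsely the size of Minsky's meridian coefficient \cite[Section~9]{minsky}.

\begin{theorem}\label{thm:main}
There are constants $K_0$ and $C$, depending only on $S$, such that for every $K\ge K_0$, every Weil--Petersson geodesic $g\colon[0,T]\to\T$ and every curve $\alpha$,
\[ \omega_\alpha(g(0),g(T))\cdot\min_t\ell_\alpha(g(t))\le C. \]
Moreover, there are geodesics with $\min_t\ell_\alpha(g(t))$ arbitrarily small for which this product is at least~$1/C$.
\end{theorem}

In particular, if $U$ is a proper subsurface, annular or not, and $d_U(g(0),g(T))\ge K_0$, then each boundary curve of $U$ has length at most $C/d_U(g(0),g(T))$ somewhere on~$g$.
The next corollary contains part~(2) of \cite[Conjecture~1.8]{bmm1}.

\begin{corollary}\label{cor:lines}
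There are constants $K_1$, $C$ and $\epsilon>0$, depending only on $S$, with the following property.
Let $g$ be a bi-infinite Weil--Petersson geodesic with filling ending laminations $\lambda^\pm$.
Then for $K\ge K_1$ and every curve~$\alpha$,
\[ \omega_\alpha(\lambda^-,\lambda^+)\cdot\inf_t\ell_\alpha(g(t))\le C. \]
If $N$ is the doubly degenerate hyperbolic 3-manifold with ending laminations $\lambda^\pm$, and $\ell_\alpha(N)\le\epsilon$, then
\[ \inf_t\ell_\alpha(g(t))\le C\sqrt{\ell_\alpha(N)}. \]
\end{corollary}

We also obtain \cite[Conjecture~1.9]{bmm1}, which was proved in that paper for recurrent rays.

\begin{corollary}\label{cor:filling}
If no curve has length tending to zero along a Weil--Petersson geodesic ray, then the ending lamination of the ray fills~$S$.
\end{corollary}

Section~\ref{sec:thin} contains the main estimate, which applies where $\alpha$ is already fairly short.
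It rests on comparing the Hessians of nearby length functions, and of a twist function, with the Hessian of~$\ell_\alpha$.
Section~\ref{sec:backtrack} supplies the coarse input, namely that geodesics do not backtrack in non-annular subsurfaces.
Special cases of this follow from the stability results in \cite{brockmasur,bmm2,modami}, and we include a full proof of the statement we need.
By itself it only brings the geodesic within bounded distance of the stratum where $\alpha$ is pinched, which gives no bound on~$\ell_\alpha$.
We combine the two parts in Section~\ref{sec:proofs}.

We do not obtain a list of all the short curves, and by~\cite{minskymodami} there can be no lower bound on length in terms of~$\omega_\alpha$ alone which matches Theorem~\ref{thm:main}.
Our constants are not effective.

\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes a constant depending only on $S$, whose value may change from line to line.
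We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ when also $B\lesssim A$.

\subsection{The Weil--Petersson metric}

Let $X=X(S)$ be the Weil--Petersson completion of~$\T$.
For a multicurve $\sigma$, the \emph{stratum} $X_\sigma$ is the set on which the curves of $\sigma$ all have length zero.
It is \emph{proper} if $\sigma\ne\varnothing$.
Tangent vectors to $\T$ are harmonic Beltrami differentials~$\mu$.
The complex structure $J\mu=i\mu$ is parallel.
We use the following facts.

\smallskip
\textbf{(W1)} \cite{wolpert03,yamada}
The space $X$ is CAT(0), and a geodesic with an endpoint in $\T$ has its interior in~$\T$.
Each $X_\sigma$ is closed and convex.
It is isometric to the product of the spaces $X(Y)$ over the components $Y$ of $S\setminus\sigma$.
We write $x_Y$ for the $Y$-coordinate of $x\in X_\sigma$.

\smallskip
\textbf{(W2)} \cite{wolpert08}
For each curve $\alpha$ we have $d(x,X_\alpha)\le\sqrt{2\pi\ell_\alpha(x)}$.
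On $\{\ell_\alpha\le L\}$, the gradient of $\ell_\alpha$ is bounded in terms of~$L$.
On $\{\ell_\alpha\le1\}$, we have $\|\nabla\ell_\alpha\|^2\asymp\ell_\alpha$, and $\Hess\ell_\alpha$ is bounded.
In particular, there is $s_0\in(0,1)$ such that $\ell_\alpha\le1$ within distance $s_0$ of~$X_\alpha$.

\smallskip
\textbf{(W3)}
Let $\gamma$ be a primitive closed geodesic, not necessarily simple.
Normalise the Fuchsian group so that $\gamma$ is represented by $z\mapsto e^{\ell_\gamma}z$, and let $\rho$ be the signed distance to the axis.
Put
\[ I_\gamma(\mu)=\int_{\Hy/\langle\gamma\rangle}\frac{|\mu|^2}{\cosh^2\rho}\,dA=\int_{\Hy/\langle\gamma\rangle}|\mu|^2\,\frac{dx\,dy}{|z|^2}. \]
Wolpert's two-sided Hessian estimate \cite[Section~3]{wolpert08} (see also Wolf~\cite{wolf}) and Gardiner's formula~\cite{gardiner} state that
\[ \Hess\ell_\gamma(\mu,\mu)\asymp I_\gamma(\mu),\qquad d\ell_\gamma(\mu)=\frac2\pi\re\int_{\Hy/\langle\gamma\rangle}\mu\,\frac{dx\,dy}{z^2}. \]
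In particular $\ell_\gamma$ is convex.
Since $I_\gamma(J\mu)=I_\gamma(\mu)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
d\ell_\gamma(\mu)^2+d\ell_\gamma(J\mu)^2\lesssim\ell_\gamma I_\gamma(\mu),\qquad |\Hess\ell_\gamma(\mu,J\mu)|\lesssim I_\gamma(\mu).
\end{equation}

\textbf{(W4)} \cite{ahlfors}
If $\mu$ is harmonic, then the path in $\T$ obtained by solving the Beltrami equation for $t\mu$ agrees to second order at $t=0$ with the geodesic tangent to~$\mu$.

\smallskip
We parametrise geodesics proportionally to arclength and write $|g|$ for the length of~$g$.
By (W1), the distance between two geodesics is a convex function, as is the distance from a geodesic to a convex set.

\subsection{Subsurface projections}

A \emph{domain} is a connected essential subsurface of positive complexity, possibly $S$ itself.
For a domain $V$ and $x\in X$, let $\pi_V(x)$ be a vertex of the curve graph $\C(V)$ in the projection of a Bers pants decomposition of~$x$.
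Write $d_V(x,y)$ for the distance between projections, and put
\[ (x|y)^V_z=\tfrac12\bigl(d_V(x,z)+d_V(z,y)-d_V(x,y)\bigr). \]

For the annulus with core $\alpha$ and $x\in\T$, let $\pi_\alpha(x)$ be a geodesic perpendicular to the core of the annular cover.
The resulting coefficient can be described as follows.
Normalise the Fuchsian group of each $x$ so that a fixed representative $a\in\pi_1S$ of $\alpha$ acts as $z\mapsto e^{\ell_\alpha(x)}z$, and identify the circles at infinity equivariantly.
Points $q^-<0<q^+$ of this circle define a \emph{twist function}
\[ \tau(x)=\ell_\alpha(x)^{-1}\log|q^+/q^-|. \]
The number of $\langle a\rangle$-translates of a point lying between two given points does not depend on~$x$.
Hence changing $q^\pm$ changes $\tau(x)-\tau(y)$ by at most~2.
Up to bounded error, $d_\alpha(x,y)=|\tau(x)-\tau(y)|$.

If a curve of length at most $L$ at $x$ cuts a domain or annulus $U$, then its projection is at a distance from $\pi_U(x)$ bounded in terms of~$L$.
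If $\ell_\alpha(x)\ge\epsilon$, then $\alpha$ is crossed by a curve whose length is bounded in terms of~$\epsilon$.
So on $\{\ell_\alpha\ge\epsilon\}$ the map $\pi_\alpha$ coarsely agrees with the projection of a short marking.
By (W2) it is coarsely Lipschitz along paths in this region, with constants depending on~$\epsilon$.

Brock proved that $X$ is quasi-isometric to the pants graph~\cite{brock}.
The following properties of that graph come from \cite{mm1,mm2,behrstock,bkmm}; see also \cite{hhs2,vokes}.
Here $M_1$ is a constant depending only on~$S$.

\smallskip
\textbf{(H1)} The graphs $\C(V)$ are uniformly hyperbolic, and the maps $\pi_V$, for $V$ a domain, are uniformly coarsely Lipschitz.

\smallskip
\textbf{(H2)} For each large $K$, the distance $d(x,y)$ agrees with $\sum_V[d_V(x,y)]_K$ up to multiplicative and additive errors depending on~$K$.
The sum is over all domains.

\smallskip
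\textbf{(H3)} Let $U$ be a domain or an annulus, and let $V$ be a domain cut by~$\partial U$.
If $d_U(x,y)\ge M_1$, then $\pi_V(\partial U)$ lies within $M_1$ of every geodesic from $\pi_V(x)$ to~$\pi_V(y)$.
When $U$ is an annulus, we assume here that $x,y\in\T$ are at distance at least 1 from~$X_{\partial U}$.
This combines Behrstock's inequality with the bounded geodesic image theorem.

\smallskip
\textbf{(H4)} For a domain $Z$ and $x,y\in X$, there is a collection of at most $C(d_Z(x,y)+1)$ proper subdomains of $Z$ such that every domain $V\subsetneq Z$ with $d_V(x,y)\ge M_1$ lies in one of them.

\smallskip
\textbf{(H5)} There is a coarsely Lipschitz map $\med\colon X^3\to X$ such that $\pi_V(\med(x,y,z))$ is within $C$ of the centre of $\pi_V(x),\pi_V(y),\pi_V(z)$ for every domain~$V$.
For each domain $U$ there is a uniformly coarsely Lipschitz map $p_U\colon X\to X(U)$ such that $\pi_Vp_U$ is within $C$ of $\pi_V$ for all domains $V\subseteq U$.
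We take $p_S$ to be the identity.

\smallskip
On $X_{\partial U}$, the map $p_U$ is within bounded distance of $x\mapsto x_U$.
Put $D_U(x,y)=d(p_U(x),p_U(y))$.
By (H2) for $U$, this is comparable to $\sum_{V\subseteq U}[d_V(x,y)]_K$, so (H4) gives
\begin{equation}\label{eq:links}
D_Z(x,y)\lesssim(d_Z(x,y)+1)\Bigl(1+\sup_{V\subsetneq Z}D_V(x,y)\Bigr).
\end{equation}
Also, a bound on $d_V(x,\sigma)$ for all domains $V$ cut by a multicurve $\sigma$ gives a bound on $d(x,X_\sigma)$.
To see this, apply (H2) to $x$ and the point of $X_\sigma$ with coordinates $p_Y(x)$.

For a geodesic $g$, we write $d_V(g)$ and $D_V(g)$ for the values on its endpoints.
Projections of paths have bounded jumps, so we may use intermediate values and first or last times up to bounded error.

\subsection{The witnesses associated to a curve}

The next lemma turns a bound on the number of segments into a bound on a sum of coefficients.

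\begin{lemma}\label{lem:witness}
There is $K_2$ such that for every $L$ there is $L'$ with the following property.
Suppose that $x_0,\dots,x_n\in X$, with $n\ge1$, satisfy $d_U(x_{i-1},x_i)\le L$ for all $i$ and all $U\in\Wit_\alpha$.
Then
\[ \sum_{U\in\Wit_\alpha}[d_U(x_0,x_n)]_{K_2}\le L'n. \]
\end{lemma}

\begin{proof}
Each $U\in\Wit_\alpha$ lies in a component $Y$ of $S\setminus\alpha$ and contains one of the two boundary components $\delta$ coming from~$\alpha$.
Fix $Y$ and $\delta$.
Let $\mathcal G$ be the graph whose vertices are the multicurves in $Y$ cutting off a pair of pants containing $\delta$, with two vertices adjacent if they intersect at most four times.
This is the model for the arc graph in \cite[Appendix~A]{vokes}.
Every pants decomposition of $Y$ determines a vertex and every vertex arises in this way, so $\mathcal G$ is connected.
Its witnesses are the domains in $Y$ which contain~$\delta$.

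By \cite[Theorem~1.1 and Corollary~1.2]{vokes}, distance in $\mathcal G$ is comparable to the sum of the large coefficients of the witnesses, for any large threshold.
Let $v_i$ be the vertex determined by a Bers pants decomposition of $p_Y(x_i)$.
Its projection to each witness is uniformly close to that of~$x_i$.
The distance formula with a threshold much larger than $L$ bounds $d_{\mathcal G}(v_{i-1},v_i)$ in terms of~$L$.
Hence $d_{\mathcal G}(v_0,v_n)$ is bounded linearly in~$n$.
The formula with a fixed threshold now gives the result.
\end{proof}

\section{Geodesics in the thin part}\label{sec:thin}

In this section we fix a curve $\alpha$, write $\ell=\ell_\alpha$, and prove the following.

\begin{proposition}\label{prop:thin}
Let $g\colon[0,T]\to\T$ be a geodesic along which $\ell\le1$.
Put $\psi(t)=d\ell(Jg'(t))$, and let $\Lambda$ be 1 plus the total variation of $1/\ell$ along~$g$.
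\begin{enumerate}
\item The geodesic $g$ is a concatenation of at most $C\Lambda$ segments $g_i$ with $d_U(g_i)\le C$ for all $U\in\Wit_\alpha$.
\item Every twist function satisfies
\[ \Bigl|\tau(g(T))-\tau(g(0))-\pi\int_0^T\frac{\psi}{\ell^2}\,dt\Bigr|\lesssim\Lambda. \]
\item We have $\int_0^T|\psi|\,\ell^{-2}\,dt\lesssim1/\min\ell$.
\end{enumerate}
\end{proposition}

Since $\ell$ is convex, $\Lambda\le3/\min\ell$.
So the proposition implies that $d_\alpha(g)\lesssim1/\min\ell$.

\subsection{Estimates at a point}

Put $E(\mu)=I_\alpha(\mu)/\ell^2$, so that $\Hess\ell(\mu,\mu)\asymp\ell^2E(\mu)$.

Let $P$ be a pair of pants adjacent to a given side of~$\alpha$.
Take the lift of $P$ which is adjacent to the axis of $a$ on that side.
Write its stabiliser as $\langle a,a_1\rangle$, where $a$, $a_1$ and $aa_1$ represent the three cuffs.
Let $\beta$ be the figure-eight geodesic represented by $b=aa_1^{-1}$, and let $\Delta$ be the distance between the axes of $a$ and~$b$.
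Let $c_0,c_1,c_2$ be the hyperbolic cosines of half the lengths of the three cuffs, in the above order.
The trace identities for $aa_1^{-1}$ and for the commutator of $a$ and $b$ give
\begin{gather*}
\cosh(\ell_\beta/2)=2c_0c_1+c_2,\\
\sinh^2(\ell/2)\,\sinh^2(\ell_\beta/2)\,\sinh^2\Delta=c_0^2+c_1^2+c_2^2+2c_0c_1c_2-1.
\end{gather*}
Hence $\ell_\beta\ge3$, and each cuff is shorter than~$\beta$.
If $\ell\le1$ and $\ell_\beta\le L$, then also
\begin{equation}\label{eq:near}
\cosh\Delta\asymp1/\ell.
\end{equation}
In this subsection, implied constants may depend on~$L$.

\begin{lemma}\label{lem:compare}
If $\ell\le1$ and $\ell_\beta\le L$, then $I_\beta(\mu)\lesssim E(\mu)$ for every~$\mu$.
\end{lemma}

\begin{proof}
Let $p$ be the point on the axis of $b$ nearest to the axis of~$a$.
On a fundamental strip for $\langle b\rangle$ containing $p$, the distance to $p$ exceeds the distance to the axis of $b$ by at most~$L$.
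Therefore
\[ I_\beta(\mu)\lesssim\int_{\Hy}\frac{|\mu(z)|^2}{\cosh^2d(z,p)}\,dA=\int_{\Hy/\langle a\rangle}|\mu(z)|^2\sum_{n\in\mathbb Z}\frac{1}{\cosh^2d(a^nz,p)}\,dA. \]
Use Fermi coordinates about the axis of $a$, with $p=(\Delta,0)$ and $z=(\rho,n_0\ell)$ for some real~$n_0$.
By \eqref{eq:near},
\begin{align*}
\cosh d(a^nz,p)&=\cosh(\rho-\Delta)+\cosh\rho\,\cosh\Delta\,\bigl(\cosh((n+n_0)\ell)-1\bigr)\\
&\gtrsim\ell\cosh\rho\,\bigl(1+(n+n_0)^2\bigr).
\end{align*}
So the sum is at most $C(\ell\cosh\rho)^{-2}$, as required.
\end{proof}

Now take such a pair of pants $P^\pm$ on each side of $\alpha$, with corresponding $b^\pm$ and~$\beta^\pm$.
Let $q^-<0<q^+$ be the attracting fixed points of $b^-$ and $b^+$.
The associated twist function $\tau$ is smooth on~$\T$.

\begin{lemma}\label{lem:twist}
If $\ell\le1$ and $\ell_{\beta^\pm}\le L$, then for every $\mu$,
\[ \bigl|d\tau(\mu)-\pi\ell^{-2}d\ell(J\mu)\bigr|^2\lesssim E(\mu)\quad\text{and}\quad|\Hess\tau(\mu,\mu)|\lesssim E(\mu). \]
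\end{lemma}

\begin{proof}
Write $E=E(\mu)$, extend $\mu$ to the lower half-plane by reflection, and set $z=e^{\ell\zeta}$ and $H=2\pi/\ell$.
In the coordinate $\zeta$, the differential $\mu$ becomes a bounded function $\nu$ on the torus $\mathbb T=\mathbb C/(\mathbb Z+iH\mathbb Z)$.
The annular cover is $A=\{0<\im\zeta<H/2\}/\mathbb Z$.
By (W3),
\begin{equation}\label{eq:flat}
\int_A|\nu|^2=E,\qquad\int_{\mathbb T}|\nu|^2=2E,\qquad d\ell(\mu)=\frac{2\ell^2}{\pi}\re\int_A\nu.
\end{equation}
The points $q^\pm$ correspond to points $\zeta^\pm$ with $\im\zeta^+=0$ and $\im\zeta^-=H/2$.

\smallskip
\emph{Step 1: a formula for the variations.}
Let $f_t$ be a quasiconformal map of $\mathbb C$ with Beltrami coefficient $t\nu$ such that $f_t(\zeta+1)=f_t(\zeta)+1$.
Up to translation, $f_t$ is the solution for $t\mu$ written in the flat coordinates of the old and new groups.
Hence the value of $\tau$ at the deformed surface is $\re(f_t(\zeta^+)-f_t(\zeta^-))$.

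For a function $\sigma\in L^p(\mathbb T)$ with $p>2$, let $\Cau\sigma$ be a solution of $\bar\partial F=\sigma$ which has period 1 and doubly periodic derivatives.
It is unique up to a constant.
Put $\Beu\sigma=\partial\Cau\sigma$.
Fourier series show that $\Beu$ preserves the norm of $L^2(\mathbb T)$.
Off the support of $\sigma$, the function $\Beu\sigma$ is the convolution over $\mathbb C/\mathbb Z$ of $\sigma$ with $-\pi/\sin^2(\pi\zeta)$.
The usual Neumann series~\cite{ahlforsbers} gives
\[ f_t=\zeta+t\,\Cau\nu+t^2\,\Cau(\nu\Beu\nu)+O(t^3), \]
locally uniformly and up to an additive constant.
So if we put $\Phi(\sigma)=\Cau\sigma(\zeta^+)-\Cau\sigma(\zeta^-)$, then by (W4)
\[ d\tau(\mu)=\re\Phi(\nu),\qquad\Hess\tau(\mu,\mu)=2\re\Phi(\nu\Beu\nu). \]

Let $G(\zeta)=\cot(\pi\zeta)+i\sgn(\im\zeta)$.
On $\mathbb C/\mathbb Z$, this function has a simple pole at 0, is bounded away from the pole, and decays exponentially in $|\im\zeta|$.
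The convolution $G*\sigma$ has mean zero on horizontal circles, and its $\bar\partial$-derivative is $\sigma$ minus the horizontal mean of~$\sigma$.
It therefore equals $\Cau\sigma$ minus the horizontal mean of $\Cau\sigma$.
This last mean, as a function of $\im\zeta$, has derivative $-2i$ times the horizontal mean of~$\sigma$.
Hence
\begin{equation}\label{eq:Phi}
\Phi(\sigma)=2i\int_A\sigma+(G*\sigma)(\zeta^+)-(G*\sigma)(\zeta^-).
\end{equation}

\emph{Step 2: estimates near the poles.}
Let $B_k$ be the disc of radius $2^{-k}$ about $\zeta^+$, for $k\ge1$.
The argument for $\zeta^-$ is the same.
We claim that
\begin{equation}\label{eq:discs}
\|\nu\|_{L^2(B_k)}\lesssim2^{-k}\sqrt E,\qquad\|\Beu\nu\|_{L^2(B_k)}\lesssim k\,2^{-k}\sqrt E.
\end{equation}
Let $q=q^+$, and let $q^*>0$ be the other fixed point of~$b^+$.
Since $\cosh\Delta=(q+q^*)/|q-q^*|$, we have $|q-q^*|\gtrsim\ell q$ by~\eqref{eq:near}.
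The quantity $I_{\beta^+}(\mu)$ is the Euclidean integral of
\[ |\mu|^2\,|q-q^*|^2\,|z-q|^{-2}\,|z-q^*|^{-2} \]
over any part of $\Hy$ in which $|z-q|/|z-q^*|$ ranges over an interval $[c,ce^{\ell_{\beta^+}}]$.
If $r\le|q-q^*|/2$, then the half-annulus $r/2\le|z-q|\le r$ lies in one such region, because $\ell_{\beta^+}\ge3$.
By Lemma~\ref{lem:compare}, the integral of $|\mu|^2$ over this half-annulus is at most $Cr^2E$.
Summing over dyadic half-annuli and changing coordinates gives the first estimate in \eqref{eq:discs} for all $k$ larger than a constant.
For the remaining $k$, it follows from~\eqref{eq:flat}.

For the second estimate we may assume $k\ge2$.
Write $\nu=\nu'+\nu''$, where $\nu'$ is the restriction of $\nu$ to $B_{k-1}\subset\mathbb T$.
Then $\|\Beu\nu'\|_{L^2(\mathbb T)}\lesssim2^{-k}\sqrt E$.
On $B_k$, the kernel for $\Beu$ gives the pointwise bound
\[ |\Beu\nu''|\lesssim\sqrt E+\sum_{j=1}^{k-2}4^j\|\nu\|_{L^1(B_j)}\lesssim k\sqrt E. \]
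This proves \eqref{eq:discs}.

\smallskip
\emph{Step 3: conclusion.}
We apply Cauchy--Schwarz on each $B_k\setminus B_{k+1}$ and use the decay of $G$ elsewhere.
This gives
\begin{align*}
|(G*\nu)(\zeta^\pm)|&\lesssim\sqrt E+\sum_k\|\nu\|_{L^2(B_k)}\lesssim\sqrt E,\\
|(G*(\nu\Beu\nu))(\zeta^\pm)|&\lesssim E+\sum_k2^k\|\nu\|_{L^2(B_k)}\|\Beu\nu\|_{L^2(B_k)}\lesssim E.
\end{align*}
By \eqref{eq:flat}, we have $\re(2i\int_A\nu)=\pi\ell^{-2}d\ell(J\mu)$ and $\int_A|\nu\Beu\nu|\lesssim E$.
Both assertions now follow from~\eqref{eq:Phi}.
\end{proof}

\subsection{Integrating along a geodesic}

A bound $\phi^2\le u''$ alone does not control $\int|\phi|$ in terms of the oscillation of $u$, since $\phi$ could be spread over many time scales.
The second derivative bounds above let us avoid this loss, by means of the following lemma.

\begin{lemma}\label{lem:calculus}
Let $u$ and $\phi$ be smooth functions on $[0,T]$ with $|\phi'|\le u''$ and $\phi^2\le\kappa u''$.
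If $\max u-\min u\le D$, then
\[ \int_0^T|\phi|\le\sqrt{18\kappa D}+5D. \]
\end{lemma}

\begin{proof}
The function $u$ is convex, so $|u'|\le3D/T$ on $[T/3,2T/3]$.
Hence there is $t_0$ in this interval with $u''(t_0)\le18D/T^2$.
For every $t$,
\[ |\phi(t)|\le|\phi(t_0)|+|u'(t)-u'(t_0)|\le\frac{\sqrt{18\kappa D}}{T}+|u'(t)|+\frac{3D}{T}. \]
Now integrate, using $\int|u'|\le2D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Write $E=E(g')$.
Since $J$ is parallel, $\psi'=\Hess\ell(g',Jg')$.
By (W3) and \eqref{eq:CS},
\begin{equation}\label{eq:ode}
\ell''\asymp\ell^2E,\qquad(\ell')^2+\psi^2\lesssim\ell^3E,\qquad|\psi'|\lesssim\ell^2E.
\end{equation}

Let $\delta\in(0,1/2)$ be a constant, to be chosen below.
Cut $g$ into at most $\Lambda/\delta$ segments on each of which $1/\ell$ varies by at most~$\delta$.
Consider one of these, and let $\ell_0$ be the initial value of $\ell$ on it.
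On this segment $\ell\asymp\ell_0$.
The function $u=\ell/\ell_0^2$ has oscillation at most $C\delta$ and satisfies $u''\asymp E$.

At the initial point, complete $\alpha$ to a pants decomposition of uniformly bounded length, and let $P^\pm$ be its pairs of pants adjacent to~$\alpha$.
The curves $\beta^\pm$ initially have length at most a constant~$L_0$.
As long as both have length at most $L=L_0+1$, Lemma~\ref{lem:compare}, (W3) and \eqref{eq:CS} give
\[ (\ell_{\beta^\pm}')^2\lesssim u'',\qquad|\ell_{\beta^\pm}''|\lesssim u''. \]
Lemma~\ref{lem:calculus}, applied to a constant multiple of $u$, shows that during this time $\ell_{\beta^\pm}$ changes by at most $C\sqrt\delta$.
Fix $\delta$ so that this is less than~1.
Then $\ell_{\beta^\pm}\le L$ on the whole segment, so the cuffs of $P^\pm$ have length at most $L$ throughout.
Every $U\in\Wit_\alpha$ is cut by one of these cuffs, since otherwise it would lie in $P^+$ or~$P^-$.
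This proves~(1).

On the same segment, take the twist function of Lemma~\ref{lem:twist} and put $\phi=\tau'-\pi\psi/\ell^2$.
That lemma gives $\phi^2\lesssim E$.
Together with \eqref{eq:ode}, it also gives
\[ |\phi'|\lesssim|\tau''|+|\psi'|\,\ell^{-2}+|\psi\ell'|\,\ell^{-3}\lesssim E. \]
By Lemma~\ref{lem:calculus}, $\int|\phi|\le C$ over the segment.
Changing to a fixed twist function costs at most 2 on each segment, so summing proves~(2).

Finally, let $\ell_k=2^k\min\ell$ for $k\ge0$.
The set on which $\ell_k\le\ell\le2\ell_k$ consists of at most two intervals.
On each, \eqref{eq:ode} gives $|\psi'|\lesssim\ell''$ and $\psi^2\lesssim\ell_k\ell''$.
Lemma~\ref{lem:calculus} shows that $\int|\psi|\lesssim\ell_k$ there, and so $\int|\psi|\,\ell^{-2}\lesssim1/\ell_k$.
Summing over $k$ proves~(3).
\end{proof}

\section{Control of backtracking}\label{sec:backtrack}

Put $\dev(x,z,y)=d(z,\med(x,z,y))$.
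By (H2) and (H5), a bound on this quantity is equivalent to a bound on $(x|y)^V_z$ for all domains~$V$.
The \emph{deviation} of a geodesic $g$ is
\[ \dev(g)=\sup_{a\le t\le b}\dev(g(a),g(t),g(b)). \]
It is at most $C(|g|+1)$.
Moving the endpoints of $g$ by at most $r$ changes it by at most $C(r+1)$.

\begin{proposition}\label{prop:backtrack}
Every geodesic in $X$ has deviation at most~$C$.
In particular, for $a\le t\le b$ and every domain~$V$,
\[ d_V(g(a),g(t))+d_V(g(t),g(b))\le d_V(g(a),g(b))+C. \]
\end{proposition}

The proof uses only the convexity and product structure in (W1), together with (H1)--(H5) and the fact that every point is near a proper stratum.

\subsection{Bottlenecks}

We begin with two statements which do not involve geodesics.
The first is standard.

\begin{lemma}\label{lem:middle}
Let $U$ be a proper domain or an annulus, and suppose that $d_U(u,v)\ge M_1$ and $d_U(v,u')\ge M_1$.
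If $U$ is an annulus, suppose that the three points are as in (H3).
Then $d(v,X_{\partial U})$ is bounded in terms of $\dev(u,v,u')$.
\end{lemma}

\begin{proof}
Let $V$ be a domain cut by $\partial U$.
By (H3), $\pi_V(\partial U)$ is close to a geodesic from $\pi_V(u)$ to $\pi_V(v)$, and to one from $\pi_V(v)$ to $\pi_V(u')$.
The triangle inequality gives $d_V(v,\partial U)\le(u|u')^V_v+C$.
As noted after \eqref{eq:links}, this suffices.
\end{proof}

Given a domain $Z$ and points $z,m\in X$, define
\[ \theta(u)=(z|u)^Z_m,\qquad\eta=1+\sup_{V\subsetneq Z}D_V(z,m),\qquad F=\{x\in X_{\partial Z}:x_Z=p_Z(m)\}. \]
Coarsely, $\theta(u)$ is the distance from $\pi_Z(m)$ to the point nearest to $\pi_Z(u)$ on a geodesic from $\pi_Z(m)$ to~$\pi_Z(z)$.
The set $F$ is convex, and is a single point if $Z=S$.

\begin{lemma}\label{lem:bottleneck}
There is $M$, depending only on $S$, such that if $\theta(u')+M\le\theta(w)\le\theta(u)-M$, then
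\begin{align*}
d(w,X_{\partial Z})&\le\dev(u,w,u')+C,\\
d(w,F)&\le\dev(u,w,u')+C\eta\,(\theta(w)+1).
\end{align*}
\end{lemma}

\begin{proof}
Let $v=\med(u,w,u')$ and $s=\theta(w)$.
Approximate the projections of $z,m,u,w,u'$ to $\C(Z)$ by a tree.
For large $M$, this shows that $\pi_Z(v)$ is within $C$ of the point at distance $s$ along a geodesic from $\pi_Z(m)$ to~$\pi_Z(z)$.
So $|\theta(v)-s|\le C$ and $d_Z(v,m)\le s+C$, while $d_Z(u,v)$ and $d_Z(v,u')$ are at least~$M_1$.
Lemma~\ref{lem:middle} gives $d(v,X_{\partial Z})\le C$, which proves the first inequality.

Next we claim that $d_V(v,m)\le d_V(z,m)+C$ for every domain $V\subsetneq Z$.
Let $r$ be the value of $\theta$ at $\pi_Z(\partial V)$.
By (H3) and hyperbolicity, $d_V(x,y)<M_1$ unless $r$ is within a constant of the interval between $\theta(x)$ and~$\theta(y)$.
Recall that $0=\theta(m)\le\theta\le\theta(z)$.
For a suitable constant $C_1$, and $M$ much larger than $C_1$, there are three cases.
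\begin{itemize}
\item If $r>s+C_1$, then $d_V(v,m)<M_1$.
\item If $r<s-C_1$, then $d_V(z,v)<M_1$.
\item If $|r-s|\le C_1$, then $d_V(z,u)<M_1$ and $d_V(u',m)<M_1$, while $\pi_V(v)$ is close to a geodesic from $\pi_V(u)$ to~$\pi_V(u')$.
\end{itemize}
The claim holds in each case.
By the distance formula, $D_V(v,m)\lesssim\eta$ for all $V\subsetneq Z$, and then $D_Z(v,m)\lesssim\eta(s+1)$ by~\eqref{eq:links}.
Since $v$ is within $C$ of the product $X_{\partial Z}$, it follows that $d(v,F)\lesssim\eta(s+1)$.
\end{proof}

We take $M$ larger than the jumps of $\theta$ along paths.
Then any path on which $\theta$ drops by $3M$ contains a point $w$ to which the lemma applies, with $u$ and $u'$ its endpoints.

\subsection{Folds}

For the rest of this section, all objects are sequences indexed by $\mathbb N$, and we suppress the index.
The symbols $O$, $o$ and $\to\infty$ refer to limits along a fixed non-principal ultrafilter.
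Thus each non-negative quantity either is $O(1)$ or tends to infinity, and an integer which is $O(1)$ may be treated as constant.
A \emph{finite concatenation} has a number of pieces independent of the index.
Fix a scale $R\to\infty$.

\begin{definition}
A \emph{fold} in a geodesic $g$ consists of times $a<t<b$, a domain $Z$ and a point $m$ such that, with $z=g(t)$ and $\theta,\eta$ as above,
\[ D_Z(z,m)\ne o(R),\qquad\eta=o(R),\qquad\theta(g(a))=O(1),\qquad\theta(g(b))=O(1). \]
\end{definition}

In a fold, $\theta(z)=d_Z(z,m)\to\infty$ by~\eqref{eq:links}.

\begin{lemma}\label{lem:fold}
If $\dev(g)\ne o(R)$, then $g$ has a fold.
If $g$ is a finite concatenation of segments each of which has deviation $o(R)$ or length $O(R)$, then $g$ has no fold, and hence $\dev(g)=o(R)$.
\end{lemma}

\begin{proof}
For the first statement, choose $a<t<b$ so that $z=g(t)$ and $m=\med(g(a),z,g(b))$ satisfy $d(z,m)\ne o(R)$.
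Let $j$ be least such that $\sup_{\xi(V)\le j}D_V(z,m)\ne o(R)$, and let $Z$ attain at least half of this supremum.
Then $\eta=o(R)$.
The conditions on $\theta$ hold because $m$ is a median.

For the second statement, suppose that there is a fold.
Choose $k\to\infty$ with $k\le\theta(z)$ and $k\eta=o(R)$.
Let $t'$ be the last time in $[t,b]$ at which $\theta\ge k$.
On $[t',b]$ the function $\theta$ is at most $k+O(1)$, and it falls from $k$ to $O(1)$.
So on the intersection of $[t',b]$ with one of the given pieces, it falls by an amount tending to infinity.

If that piece has length $O(R)$, then the intersection contains unboundedly many disjoint subsegments on which $\theta$ drops by~$3M$.
The shortest of them has length $o(R)$.
So whichever type of piece we have, there is a subsegment of $[t',b]$ with deviation $o(R)$ on which $\theta$ drops by~$3M$.
By Lemma~\ref{lem:bottleneck}, it contains a point at distance $o(R)+O(k\eta)=o(R)$ from~$F$.

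The same argument gives such a point in $g([a,t])$.
Since $F$ is convex, $d(z,F)=o(R)$.
The function $D_Z(\cdot,m)$ is coarsely Lipschitz and is bounded on~$F$.
Hence $D_Z(z,m)=o(R)$, a contradiction.
\end{proof}

\subsection{Induction on complexity}

The next lemma subdivides a path by dealing with the subsurfaces of highest complexity first.
This is the scheme used for annulus systems in \cite[Section~3.3]{vokes}, and it goes back to the hierarchies of~\cite{mm2}.

\begin{lemma}\label{lem:cover}
Let $h\colon[0,T]\to X(W)$ be a geodesic with $\dev(h)=O(1)$ and $d_W(h)=O(1)$.
Then $h$ is a finite concatenation of segments, each lying within $O(1)$ of a proper stratum of~$X(W)$.
\end{lemma}

\begin{proof}
Let $j<\xi(W)$ be least such that $\sup_{\xi(V)>j}d_V(h)=O(1)$.
We induct on~$j$.
If $j=0$, then $|h|=O(1)$ by (H2), and $h$ is near the stratum of a Bers curve of~$h(0)$.

Suppose $j\ge1$.
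Applying (H4) repeatedly, starting from $W$, we see that only $O(1)$ domains $V$ of complexity $j$ have $d_V(h)\ge M_1$.
Consider those with $d_V(h)\to\infty$.
For each, let $a_V$ be the first time with $d_V(h(0),h(a_V))\ge M_1$, and let $b_V$ be the last time with $d_V(h(b_V),h(T))\ge M_1$.
Then $a_V<b_V$.
By Lemma~\ref{lem:middle} and convexity, $h([a_V,b_V])$ lies within $O(1)$ of $X_{\partial V}$.

Cut $h$ at all the times $a_V$ and $b_V$, and let $h'$ be a piece which lies in none of the intervals $[a_V,b_V]$.
Then $d_V(h')=O(1)$ for each of the chosen domains.
For every other domain, $d_V(h')\le d_V(h)+O(1)$ uniformly, because $\dev(h)=O(1)$.
Hence $\sup_{\xi(V)\ge j}d_V(h')=O(1)$, and the inductive hypothesis applies to~$h'$.
\end{proof}

\begin{lemma}\label{lem:stable}
Suppose that Proposition~\ref{prop:backtrack} holds for all surfaces of complexity less than~$\xi(S)$.
If a geodesic $g$ lies within $O(R)$ of a proper stratum of $X$, then $\dev(g)=o(R)$.
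\end{lemma}

\begin{proof}
First, a geodesic contained in a proper stratum $X_\sigma$ has bounded deviation.
Indeed, its projection to a domain cut by $\sigma$ is bounded, and for every other domain the hypothesis applies to one of its coordinates.
Hence a geodesic within $o(R)$ of a proper stratum has deviation $o(R)$.

Say that a domain $W$ \emph{drives} $g$ if $g$ lies within $O(R)$ of $X_{\partial W}$ and $|g|=O(D_W(g)+R)$.
For example, $S$ drives every geodesic.
If $W$ drives $g$, choose points of $X_{\partial W}$ within $O(R)$ of the endpoints of $g$, whose $W$-coordinates are the images of these endpoints under~$p_W$.
Let $h$ be the geodesic joining them.
Then $d(g(t),h(t))=O(R)$, and $h_W$ has constant speed.
So a subsegment $g_1$ with $|g_1|=\lambda|g|$ has $D_W(g_1)=\lambda D_W(g)+O(R)$.
It follows that $W$ drives every subsegment of~$g$.

We also have the following.

\smallskip
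\noindent$(*)$ \emph{Suppose that $W$ drives $g$, and that $g$ lies within $O(R)$ of $X_{\partial W\cup\gamma}$ for a curve $\gamma$ in~$W$.
Then either $|g|=O(R)$, or a component of $W\setminus\gamma$ of positive complexity drives~$g$.}

\smallskip
\noindent This holds because the product structure gives $D_W(g)=O(R+\sum_{W'}D_{W'}(g))$, where $W'$ ranges over those components.

By $(*)$ with $W=S$ and Lemma~\ref{lem:fold}, it is enough to prove that $\dev(g)=o(R)$ whenever a proper domain $W$ drives~$g$.
We induct on~$\xi(W)$.

\smallskip
\emph{Case 1: $d_W(g)=O(1)$.}
By hypothesis $h_W$ has bounded deviation, so Lemma~\ref{lem:cover} applies to it.
Thus $g$ is a finite concatenation of segments, each within $O(R)$ of some $X_{\partial W\cup\gamma}$.
By $(*)$, each of these has length $O(R)$ or is driven by a domain of smaller complexity.
In the latter case it has deviation $o(R)$ by induction.
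(When $\xi(W)=1$ only the former case occurs.)
Now apply Lemma~\ref{lem:fold}.

\smallskip
\emph{Case 2: $d_W(g)\to\infty$.}
Let $a$ be the first time with $d_W(g(0),g(a))\ge3M$.
By Case~1, $g|_{[0,a]}$ has deviation $o(R)$.
Apply Lemma~\ref{lem:bottleneck} with $Z=W$, $z=u=g(0)$ and $m=u'=g(a)$.
This gives $a'\le a$ with $d(g(a'),X_{\partial W})=o(R)$.
Working from the other end gives $b'\ge a'$ such that $d(g(b'),X_{\partial W})=o(R)$ and the segment after $b'$ has deviation $o(R)$.
By convexity and the first paragraph of the proof, $g|_{[a',b']}$ also has deviation $o(R)$.
Again apply Lemma~\ref{lem:fold}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:backtrack}]
We induct on $\xi(S)$.
If the statement fails, there is a sequence of geodesic segments $g$ with $R=\dev(g)\to\infty$.
By Lemma~\ref{lem:fold}, $g$ has a fold $(a,t,b,Z,m)$.

Choose $a'\in[a,t]$ with $\theta(g(a))+M\le\theta(g(a'))=O(1)$, and choose $b'\in[t,b]$ similarly.
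By Lemma~\ref{lem:bottleneck}, the points $g(a')$ and $g(b')$ lie within $R+O(\eta)=O(R)$ of~$F$.
So the whole segment $g|_{[a',b']}$ lies within $O(R)$ of~$F$, and it still has a fold.
If $Z=S$, then this segment has length $O(R)$.
If $Z\ne S$, then it has deviation $o(R)$ by Lemma~\ref{lem:stable}.
Both possibilities contradict Lemma~\ref{lem:fold}.
\end{proof}

\section{The length bound}\label{sec:proofs}

We now return to individual geodesics.
To reach the region where Proposition~\ref{prop:thin} applies, we push segments towards the stratum.
Recall the constant $s_0$ from (W2).

\begin{proposition}\label{prop:outside}
There is $M_2$, depending only on $S$, with the following property.
Let $g$ be a geodesic in $\T$ which stays at distance at least $s_0$ from~$X_\alpha$.
Then $d_U(g)\le M_2$ whenever $U\in\Wit_\alpha$ or $U$ is the annulus with core~$\alpha$.
\end{proposition}

\begin{proof}
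Put $f=d(\cdot,X_\alpha)$.
By (W2), $\ell_\alpha\ge s_0^2/2\pi$ wherever $f\ge s_0$.
So $\pi_U$ is uniformly coarsely Lipschitz along paths in this region, including when $U$ is an annulus.

Consider a subsegment on which $f\ge1$.
If its $U$-coefficient exceeds a suitable constant, then it contains a point at $U$-distance at least $M_1$ from both its endpoints.
By Lemma~\ref{lem:middle} and Proposition~\ref{prop:backtrack}, this point is at distance less than a constant $R_0\geq 1$ from $X_{\partial U}\subseteq X_\alpha$.
Hence subsegments on which $f\ge R_0$ have bounded $U$-coefficient.

Since $f$ is convex along $g$, we can cut the rest of $g$ into a bounded number of segments on each of which $c\le f\le c+s_0/2$, for some $c\in[s_0,R_0]$.
Let $g_1$ be one of these, with endpoints $x$ and~$y$.
Let $x'$ and $y'$ be the points at distance $s_0$ from $X_\alpha$ on the shortest paths from $x$ and $y$ to~$X_\alpha$.
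Then $d(x,x')$ and $d(y,y')$ are at most $c-s_0/2$, and $d_U(x,x')$ and $d_U(y,y')$ are bounded.

Let $g_2$ be the geodesic from $x'$ to $y'$, which lies in~$\T$.
By convexity, $f\le s_0$ on $g_2$, and $g_2$ stays within $c-s_0/2$ of~$g_1$.
As $f\ge c$ on $g_1$, it follows that $f\ge s_0/2$ on~$g_2$.
Thus $s_0^2/8\pi\le\ell_\alpha\le1$ on~$g_2$.
Proposition~\ref{prop:thin} now bounds $d_U(g_2)$, and hence also $d_U(g_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K_0>\max\{K_2,M_2\}$.
Let $I$ be the interval of times at which $d(g(t),X_\alpha)\le s_0$.
If $I$ is empty, then $\omega_\alpha(g(0),g(T))=0$ by Proposition~\ref{prop:outside}.

Otherwise, $\ell_*=\min_t\ell_\alpha(g(t))$ is at most~1.
Apply Proposition~\ref{prop:thin} to $g|_I$, and Proposition~\ref{prop:outside} to the at most two remaining segments.
We find that $d_\alpha(g)\lesssim1/\ell_*$.
We also find that $g$ is a concatenation of at most $C/\ell_*$ segments on which all the coefficients $d_U$, for $U\in\Wit_\alpha$, are uniformly bounded.
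Lemma~\ref{lem:witness} gives $\omega_\alpha(g(0),g(T))\lesssim1/\ell_*$.

It remains to show that the rate is optimal.
Take a point at which $\ell_\alpha=\ell_*$ is very small and every other curve has length bounded below.
Let $g$ be the unit speed geodesic leaving this point in the direction of $J\nabla\ell_\alpha$, and let $T=c\sqrt{\ell_*}$ for a small constant~$c$.
Since $\ell_\alpha'(0)=0$, the minimum of $\ell_\alpha$ on $g$ is~$\ell_*$.
The other strata are at a definite distance, so $g$ is defined on $[0,T]$.

By (W2), $|\psi(0)|\asymp\sqrt{\ell_*}$, and both $\ell_\alpha''$ and $\psi'$ are bounded.
So for small $c$, on $[0,T]$ we have $\ell_\alpha\le\ell_*(1+Cc^2)$, while $\psi$ keeps its sign and satisfies $|\psi|\asymp\sqrt{\ell_*}$.
Hence
\[ \Bigl|\int_0^T\frac{\psi}{\ell_\alpha^2}\,dt\Bigr|\gtrsim\frac{c}{\ell_*},\qquad\Lambda\lesssim1+\frac{c^2}{\ell_*}. \]
Fix $c$ small enough.
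Then Proposition~\ref{prop:thin}(2) gives $d_\alpha(g)\gtrsim1/\ell_*$ for all sufficiently small~$\ell_*$.
\end{proof}

For the corollaries, we recall some definitions from~\cite{bmm1}.
An \emph{ending measure} of a ray is a projective limit of distinct Bers curves along it, and a \emph{pinching curve} is a curve whose length tends to zero.
The \emph{ending lamination} is the union of the pinching curves and the supports of the ending measures.

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
Choose times $t_n^\pm\to\pm\infty$ and Bers curves $\gamma_n^\pm$ at $g(t_n^\pm)$ which converge projectively to measures supported on~$\lambda^\pm$.
Every Hausdorff limit of these curves contains~$\lambda^\pm$.
So for each proper subsurface $U$ and all large $n$, the curve $\gamma_n^\pm$ cuts $U$ and its projection is uniformly close to $\pi_U(\lambda^\pm)$.
The same is then true of $\pi_U(g(t_n^\pm))$.

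Take $K_1$ sufficiently large compared with~$K_0$.
Then any finite partial sum of $\omega_\alpha(\lambda^-,\lambda^+)$ is, for large $n$, at most twice the value of $\omega_\alpha(g(t_n^-),g(t_n^+))$ with threshold~$K_0$.
The first inequality now follows from Theorem~\ref{thm:main}.

Minsky proved that, for a fixed large threshold, every curve which is sufficiently short in $N$ satisfies
\[ \ell_\alpha(N)\gtrsim(1+\omega_\alpha(\lambda^-,\lambda^+))^{-2}; \]
see the Short Curve Theorem and Section~9 of~\cite{minsky}.
For small $\epsilon$ this gives $\omega_\alpha(\lambda^-,\lambda^+)\gtrsim\ell_\alpha(N)^{-1/2}$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filling}]
A ray of finite length converges to a proper stratum, and so has a pinching curve.
Hence our ray $r$ has infinite length.
Write $e_V(t)=d_V(r(0),r(t))$.
By Proposition~\ref{prop:backtrack}, $e_V(t)\ge e_V(s)-C$ whenever $s\le t$.

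By (H2), there is a largest $j\ge1$ such that the numbers $e_V(t)$ with $\xi(V)=j$ are not uniformly bounded.
Applying (H4) repeatedly, the number of domains of complexity $j$ with $e_V(t)\ge M_1$ is bounded independently of~$t$.
By the coarse monotonicity of $e_V$, only finitely many of these domains ever have $e_V(t)\ge M_1+C$.
So a single domain $V$ has $e_V(t)\to\infty$.

If $V\ne S$, then Theorem~\ref{thm:main} shows that $\inf_t\ell_\alpha(r(t))=0$ for each curve $\alpha$ of~$\partial V$.
Since $\ell_\alpha$ is positive and convex, it tends to zero, contrary to hypothesis.
Hence $V=S$.

By Proposition~\ref{prop:backtrack}, $(r(s)|r(t))^S_{r(0)}\ge e_S(s)-C$ for $s\le t$.
So the Bers curves of $r(t)$ converge to a point in the Gromov boundary of~$\C(S)$.
By Klarreich's theorem~\cite{klarreich}, every projective accumulation point of these curves is supported on the corresponding filling lamination.
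This lamination is therefore contained in the ending lamination of~$r$.
\end{proof}

\end{document}
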